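\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gp}{gp}

\title{Theorems on finite images of free solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

\noindent By a theorem of Dixon, Formanek, Poland and Ribes \cite{DFPR}, two finitely generated groups have the same finite images exactly when their profinite completions are isomorphic. The \emph{genus} of a finitely generated residually finite group $G$ is the set of isomorphism classes of finitely generated residually finite groups with the same finite images as $G$. Remeslennikov asked whether the genus of a free group, and the genus of a free solvable group, consists of a single class \cite[Problem 5.48]{Kour}.

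Let $S_{n,d}$ be the free solvable group of rank $n$ and derived length $d$. The answer is plainly affirmative for $d=1$, and Wykowski proved that it is affirmative for $d=2$ \cite{Wy}. Specially constructed solvable groups can have infinite genus \cite{Pi}, and even uncountable genus \cite{NS}. For $d\geqslant 3$ it is known that finitely generated subgroups of free solvable groups need not be closed in the profinite topology \cite{Ag}, and that the membership problem for them is unsolvable \cite{Um}.

Call a finitely generated subgroup $G$ of a group $S$ a \emph{Grothendieck subgroup} if the inclusion induces an isomorphism $\widehat G\to\widehat S$ of profinite completions. Our main result is the following.

\begin{theorem}\label{th1}
Let $n\geqslant 2$ and $d\geqslant 3$.

{\rm (a)} The group $S_{n,d}$ has infinitely many pairwise non-isomorphic Grothendieck subgroups, none of which is isomorphic to $S_{n,d}$.

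{\rm (b)} No algorithm decides, from a finite generating set of a Grothendieck subgroup $G$ of $S_{n,d}$, whether $G=S_{n,d}$. Nor does any algorithm decide whether $G\cong S_{n,d}$.
\end{theorem}

\noindent Subgroups of $S_{n,d}$ are residually finite. So Remeslennikov's question on free solvable groups has a negative answer in all the remaining cases. We say nothing about his question on absolutely free groups.

An element of a relatively free group is \emph{primitive} if it belongs to a basis. A word $r$ in $n+1$ variables \emph{preserves measure} on a finite group $\Gamma$ if the equation $r=g$ has exactly $|\Gamma|^n$ solutions for each $g\in\Gamma$. Puder and Parzanchevski \cite{PP} showed that a word which preserves measure on all finite groups is primitive in the free group. Timoshenko \cite{Ti} obtained the corresponding statement for the variety of metabelian groups. The next theorem shows that it fails for larger derived length. It also shows that one defining relation is enough for a counterexample to Remeslennikov's question.

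\begin{theorem}\label{th2}
Let $n\geqslant 7$ and $d\geqslant 3$. There is a non-primitive element $r\in S_{n+1,d}$ which preserves measure on every finite solvable group of derived length at most $d$. It can be chosen so that the quotient of $S_{n+1,d}$ by the normal closure of $r$ is residually finite, has the same finite images as $S_{n,d}$, and is not isomorphic to $S_{n,d}$.
\end{theorem}

Jaikin-Zapirain \cite{JZ} proved that the groups in the genus of a free group are residually finite $p$-groups for all primes $p$. For free solvable groups we obtain a restriction which bounds the size of the genus. Define restricted wreath products by $W_{k,0}=1$ and $W_{k,j+1}=\Z^k\wr W_{k,j}$.

\begin{theorem}\label{th3}
A finitely generated residually finite group with the same finite images as $S_{n,d}$ embeds in $W_{k,d}$ for some $k$.
\end{theorem}

\noindent The groups $W_{k,d}$ have only countably many finitely generated subgroups. Hence Theorems \ref{th1} and \ref{th3} give

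\medskip
\noindent {\bf Corollary.} {\sl For $n\geqslant 2$ and $d\geqslant 3$ the genus of $S_{n,d}$ is countably infinite.}
\medskip

The method uses Fox derivatives, as does Krasnikov's proof of freedom theorems for products of groups \cite{Kr}. There a subgroup of $F/[N,N]$ is recognized by the vanishing of certain Fox derivatives in $\Z[F/N]$, and defining relations are studied through their rows of derivatives over an Ore domain. We require a derivative to vanish only in a quotient module of $\Z[F/N]$, and we choose a module that finite groups cannot detect. This is a module counterpart of the way Platonov and Tavgen' \cite{PT} used groups without finite images. Our modules come from Berger's aperiodic tilings \cite{Be}. Infinite simple modules over finitely generated metabelian groups go back to Hall \cite{Ha}, and tilings were applied to other problems on metabelian groups by Lohrey and Steinberg \cite{LS}.

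\section{Fox derivatives and subgroups defined by them}

\noindent Modules are left modules unless we say otherwise. We put $[g,h]=ghg^{-1}h^{-1}$, write $\gp(X)$ for the subgroup generated by $X$, and write $G^{(j)}$ for the terms of the derived series, with $G^{(0)}=G$. An abelian normal subgroup is a module under $g\cdot v=gvg^{-1}$, and is then written additively. The linear extension of $g\mapsto g^{-1}$ to a group ring is denoted by $\xi\mapsto\xi^*$. A module over a domain is \emph{torsion-free} if $\xi v=0$ implies $\xi=0$ or $v=0$.

Let $F$ be the free group with basis $x_1,\ldots,x_n$. The Fox derivatives $D_i\colon F\to\Z[F]$ are determined by
$$D_i(x_i)=1,\qquad D_i(x_j)=0\quad(j\neq i),\qquad D_i(uv)=D_i(u)+uD_i(v).$$
Put $D(u)=(D_1(u),\ldots,D_n(u))$. We use the following known facts.

\smallskip
1) (The Magnus embedding \cite{Ma,Fx,RS}.) Let $N$ be normal in $F$, let $Q=F/N$, and evaluate the derivatives in $\Z[Q]$. The homomorphism $F\to\Z[Q]^n\rtimes Q$, $u\mapsto(D(u),uN)$, has kernel $[N,N]$. The map $D$ identifies $N/[N,N]$ with a submodule of $\Z[Q]^n$, and the quotient is isomorphic to the augmentation ideal of $\Z[Q]$. This ideal is a free abelian group, so $D$ also embeds $N/[N,N]N^q$ in $(\Z/q\Z)[Q]^n$ for every $q\geqslant1$.

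2) (The chain rule \cite{Fx}.) Let $V$ be an abelian normal subgroup of a group $\Gamma$, and let $g_i\in\Gamma$, $v_i\in V$, $u\in F$. If $x_i$ acts on $V$ as $g_i$ does, then
\begin{equation}\label{chain}
u(v_1g_1,\ldots,v_ng_n)=\Bigl(\sum_i D_i(u)v_i\Bigr)\,u(g_1,\ldots,g_n).
\end{equation}

3) Let $L$ be a subgroup of some $W_{k,j}$. Then $L$ is a residually finite $p$-group for every prime $p$ \cite{Gr}. It has a finite normal series with torsion-free abelian factors, so it is right-orderable, and $\Z[L]$ and $\F_p[L]$ have no zero divisors. The ring $\Z[L]$ satisfies the left and right Ore conditions \cite{Lw}. By 1), all this applies to free solvable groups of finite rank.
\smallskip

\begin{lemma}\label{ore}
Let $L\leqslant W_{k,j}$ and let $P$ be a finitely generated torsion-free $\Z[L]$-module. Then $P\rtimes L$ embeds in $W_{k',j+1}$ for some $k'$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the skew field of fractions of $\Z[L]$. The module $P$ embeds in $\mathcal D\otimes P\cong\mathcal D^l$ for some finite $l$. Multiplication on the right by a common denominator of the coordinates of its generators embeds $P$ in $\Z[L]^l$. Thus $P\rtimes L$ embeds in $\Z^l\wr L$, and we can take $k'=\max\{k,l\}$.
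\end{proof}

Until the last section we assume that $n\geqslant2$ and $d\geqslant3$, and we put
$$S=F/F^{(d)},\quad M=F^{(d-1)}/F^{(d)},\quad Q=S/M,\quad R=\Z[Q],\quad A=Q^{(d-2)}.$$
By 1), the $D_i$ are well-defined maps $S\to R$, and their restrictions to $M$ are $R$-linear. By 1) and 3), $M$ is a nonzero torsion-free $R$-module. Likewise $A$ is a nonzero torsion-free $\Z[Q/A]$-module, and it is a free abelian group.

\begin{lemma}\label{sub}
Let $E=R/(R\rho_1+\cdots+R\rho_l)$, let $e$ be the image of $1$ in $E$, and suppose that $D_1(m)e=-e$ for some $m\in M$. Then
$$G=\{g\in S\mid D_1(g)e=0\}$$
is the subgroup generated by
\begin{equation}\label{gens}
mx_1,\ x_2,\ldots,x_n,\ \rho_1\cdot m,\ldots,\rho_l\cdot m.
\end{equation}
Moreover, $GM=S$ and $M/(G\cap M)\cong E$.
\end{lemma}
\begin{proof}
The product rule shows that $G$ is a subgroup. It contains $x_2,\ldots,x_n$, and
$$D_1(mx_1)e=(D_1(m)+1)e=0,\qquad D_1(\rho_j\cdot m)e=-\rho_je=0.$$
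So $G$ contains the subgroup $G_0$ generated by (\ref{gens}). Clearly $G_0M=S$. The map $M\to E$, $v\mapsto D_1(v)e$, is $R$-linear with kernel $G\cap M$. It is surjective because it takes $m$ to $-e$.

It remains to show that $G\cap M\leqslant G_0$. Since $G_0M=S$, the intersection $G_0\cap M$ is a submodule of $M$. Let $v\in G\cap M$. Then $D_1(v)\in\sum R\rho_j$, whence $D_1(v)\cdot m\in G_0$. By (\ref{chain}), the endomorphism of $S$ which sends $x_1$ to $mx_1$ and fixes $x_2,\ldots,x_n$ sends $v$ to $v+D_1(v)\cdot m$. The image of this endomorphism lies in $G_0$. Hence $v\in G_0$.
\end{proof}

\begin{lemma}\label{prof}
Let $G\leqslant S$, $GM=S$ and $E=M/(G\cap M)$. Suppose that $\Hom_R(E,V)=\Ext^1_R(E,V)=0$ for every finite $R$-module $V$. Then $\widehat G\to\widehat S$ is an isomorphism.
\end{lemma}
\begin{proof}
Put $M_0=G\cap M$, so that $G/M_0=Q$. Let $\varphi$ be a homomorphism from $S$ to a finite group. Then $\varphi(M)/\varphi(M_0)$ is a finite quotient module of $E$, and so it is zero. Hence $\varphi(G)=\varphi(S)$. This proves that $\widehat G\to\widehat S$ is surjective.

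For injectivity it suffices to extend to $S$ an arbitrary homomorphism $\varphi$ from $G$ to a finite group. The group $V=\varphi(M_0)$ is a finite $R$-module. As $\Ext^1_R(E,V)=0$, the restriction of $\varphi$ to $M_0$ extends to an $R$-linear map $\theta\colon M\to V$. Put $\tilde\varphi(vg)=\theta(v)\varphi(g)$ for $v\in M$, $g\in G$. This is well defined because $\theta$ and $\varphi$ agree on $M_0$. It is a homomorphism because $\theta(gvg^{-1})=\varphi(g)\theta(v)\varphi(g)^{-1}$.
\end{proof}

Suppose that a group $G$ has a largest abelian normal subgroup $M_0$. Let $\pi(G)$ be the set of primes $q$ for which the $\F_q[G/M_0]$-module $M_0/qM_0$ has a nonzero element with nonzero annihilator. This set depends only on the isomorphism class of $G$.

\begin{lemma}\label{inv}
We have $\pi(S)=\varnothing$. Let $G\leqslant S$, $GM=S$ and $E=M/(G\cap M)$. If $pE=0$ for a prime $p$, and $E$ is not torsion-free over $\F_p[Q]$, then $\pi(G)=\{p\}$.
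\end{lemma}
\begin{proof}
Put $M_0=G\cap M$. It contains $pM$, so we can choose $0\neq v\in M_0$. If $g$ lies in an abelian normal subgroup of $G$, then $[g,[g,v]]=1$, that is, $(g-1)^2\cdot v=0$. Since $M$ is torsion-free over $R$, this forces $g\in M_0$. Thus $M_0$ is the largest abelian normal subgroup of $G$. In the same way $M$ is the largest abelian normal subgroup of $S$.

By 1), $M/qM$ embeds in $\F_q[Q]^n$ for every prime $q$, so $\pi(S)=\varnothing$. If $q\neq p$, then $M_0\cap qM=qM_0$. Hence $M_0/qM_0$ embeds in $M/qM$, and $q\notin\pi(G)$. Finally, $M_0/pM_0$ contains $pM/pM_0\cong E$, so $p\in\pi(G)$.
\end{proof}

\section{Finitely presented modules without finite images}\label{secmod}

\noindent A \emph{tile set} is a finite set $T=\{1,\ldots,k\}$ with two binary relations, which say which tiles may stand immediately to the right of a given tile and which may stand immediately above it. A \emph{tiling} is a map $\Z^2\to T$ that obeys these rules. It is \emph{periodic} if it is invariant under a subgroup of finite index in $\Z^2$. Berger \cite{Be} proved the following two statements.

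\smallskip
4) There is a tile set $T_0$ which has a tiling but no periodic tiling.

5) No algorithm decides whether a given tile set has a tiling.
\smallskip

Throughout this section we fix a finite set $Y\subset A$ and a nonzero element $\gamma\in\Z[\gp(Y)]$. Homomorphisms from a group to the multiplicative group of a field are extended linearly to the group ring.

\begin{lemma}\label{sta}
There are elements $s,t\in Q\setminus A$ and $a\in A$ such that the group $K=\gp(s,t,Y)$ has the following properties.

{\rm (a)} There is a homomorphism $\chi_0\colon K\to{\bf Q}^\times$ with $\chi_0(\gamma)\neq0$.

{\rm (b)} The elements $a_{ij}=s^it^jat^{-j}s^{-i}$ $(i,j\in\Z)$ form a basis of a free abelian group $A_0$, and $A_0\cap K=1$.

{\rm (c)} We have $sa_{ij}s^{-1}=a_{i+1,j}$ and $ta_{ij}t^{-1}=a_{i,j+1}$, and $Y$ centralizes $A_0$.
\end{lemma}
\begin{proof}
Put $\bar Q=Q/A=S_{n,d-2}$. Let $U$ be a normal subgroup of finite index in $\bar Q$, and let $Q_1$ be its preimage in $Q$. The Magnus embedding of $Q$, followed by reduction modulo $U$, maps $Q_1$ homomorphically to $\Z[\bar Q/U]^n$, a free abelian group of finite rank. Since $\bar Q$ is residually finite, we can choose $U$ so that this map is injective on the support of $\gamma$. Then $\gamma$ is sent to a nonzero Laurent polynomial. This polynomial is nonzero at some point with nonzero rational coordinates. Evaluation at that point gives a homomorphism $\chi_0\colon Q_1\to{\bf Q}^\times$ with $\chi_0(\gamma)\neq0$.

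The last nontrivial term of the derived series of $\bar Q$ is free abelian of rank at least $2$. Hence $U$ contains a subgroup $B\cong\Z^2$. Passing to a subgroup of finite index in $B$, we may assume that $|\bar Q:B|>|Y|+1$. Let $s,t\in Q_1$ be preimages of a basis of $B$. Then $K\leqslant Q_1$, which gives (a).

The $\Z[B]$-module $K\cap A$ is generated by $Y$ and $[s,t]$, so its rank is at most $|Y|+1$. The module $A$ contains a copy of $\Z[\bar Q]$, so its rank over $\Z[B]$ is at least $|\bar Q:B|$. Therefore some $a\in A$ has an image in $A/(K\cap A)$ whose annihilator in $\Z[B]$ is zero. This gives (b). Property (c) holds because $[s,t]$ and $Y$ lie in the abelian group $A$.
\end{proof}

Fix such $s,t,a,\chi_0$, and put $H=\gp(A_0,K)=A_0\rtimes K$. Choose $p_0$ greater than every prime that divides the numerator or denominator of one of the numbers $\chi_0(\gamma)$, $\chi_0(s)$, $\chi_0(t)$, $\chi_0(y)$ $(y\in Y)$.

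Let $T=\{1,\ldots,k\}$ be a tile set and let $p>\max\{p_0,k\}$ be a prime. Reducing $\chi_0$ modulo $p$, we get a homomorphism $\chi\colon K\to\F_p^\times$ with $\chi(\gamma)\neq0$. When its values occur as coefficients in $R$, we represent them by integers. By interpolation there is a polynomial $\psi$ in three variables over $\Z$ with the following property: for $i,j,l\in T$ the number $\psi(i,j,l)$ is divisible by $p$ if and only if $j$ may stand to the right of $i$ and $l$ may stand above $i$. Put
\begin{gather*}
\rho_1=p,\qquad \rho_2=(a-1)(a-2)\cdots(a-k),\qquad \rho_3=\psi(a_{00},a_{10},a_{01}),\\
\rho_4=s-\chi(s),\qquad \rho_5=t-\chi(t).
\end{gather*}
Define
\begin{equation}\label{defE}
E(T,p)=R\Big/\Bigl(\sum_{j=1}^5R\rho_j+\sum_{y\in Y}R\,(y-\chi(y))\Bigr),
\end{equation}
and let $e$ be the image of $1$. Thus $pE(T,p)=0$, and $he=\chi(h)e$ for all $h\in K$.

\begin{proposition}\label{mod}
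The module $E=E(T,p)$ is nonzero if and only if $T$ has a tiling. If $T$ has no periodic tiling, then for every finite $R$-module $V$:

{\rm (a)} the only element of $V$ annihilated by $\rho_1,\ldots,\rho_5$ is zero;

{\rm (b)} $\Hom_R(E,V)=\Ext^1_R(E,V)=0$.
\end{proposition}
\begin{proof}
Let $\Lambda=\Z[A_0]$, the ring of Laurent polynomials in the $a_{ij}$. Let $J$ be the ideal of $\Lambda$ generated by the conjugates of $\rho_1,\rho_2,\rho_3$ under $K$.

Let $C$ be the $\Z[H]$-module defined by (\ref{defE}) with $\Z[H]$ in place of $R$. Then $E=R\otimes_{\Z[H]}C$. If the relations $\rho_2,\rho_3$ are omitted from the definition of $C$, we obtain the module induced from the character $\chi$ of $K$. That module is $\Lambda/p\Lambda$, with $A_0$ acting by multiplication and $h\in K$ acting by $f\mapsto\chi(h)hfh^{-1}$. Its submodules are the ideals invariant under conjugation by $K$. Consequently $C=\Lambda/J$. Since $R$ is a free right $\Z[H]$-module, $E\neq0$ if and only if $J\neq\Lambda$.

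A tiling $\tau$ defines a ring homomorphism $\Lambda\to\F_p$, $a_{ij}\mapsto\tau(i,j)$, which vanishes on $J$. Conversely, consider a homomorphism from $\Lambda/J$ to a field. The field has characteristic $p$ because of $\rho_1$. The images of the $a_{ij}$ lie in $T\subset\F_p$ because of $\rho_2$, and they form a tiling because of $\rho_3$. Every proper ideal lies in a maximal one, so the first assertion follows.

Now suppose that $T$ has no periodic tiling, and let $V$ be finite. For some $l\geqslant1$ the elements $s^l$ and $t^l$ act trivially on $V$. So the annihilator $J_V$ of $V$ in $\Lambda$ contains all the differences $a_{i+l,j}-a_{ij}$ and $a_{i,j+l}-a_{ij}$. A maximal ideal containing $J+J_V$ would therefore give a periodic tiling. Hence $J+J_V=\Lambda$, and there is an element $f\in J$ which acts on $V$ as the identity.

(a) Let $\rho_1,\ldots,\rho_5$ annihilate $v\in V$. Then $s$ and $t$ multiply $v$ by nonzero elements of $\F_p$. So the annihilator of $v$ in $\Lambda$ is invariant under conjugation by $s^{\pm1}$ and $t^{\pm1}$, and hence contains $J$. Thus $v=fv=0$.

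(b) By (a), $\Hom_R(E,V)=0$. By Shapiro's lemma, $\Ext^1_R(E,V)\cong\Ext^1_{\Z[H]}(C,V)$. Take an exact sequence of $\Z[H]$-modules
$$0\to V\to X\to C\to0$$
and put $X_0=\{x\in X\mid Jx=0\}$. This is a submodule, since $J$ is invariant under conjugation by $H$. We have $X_0\cap V=0$, since $f$ acts on $V$ as the identity. For $x\in X$ we have $Jx\subseteq V$, so
$$J(1-f)x=(1-f)Jx=0.$$
Therefore $x=fx+(1-f)x\in V+X_0$. Thus $X=V\oplus X_0$, and the sequence splits.
\end{proof}

\section{The theorem on finite images for subgroups of free solvable groups}

\noindent We now choose $Y$ and $\gamma$ so that Lemma \ref{sub} applies to $E(T,p)$.

A nonzero element of $M$ has a nonzero Fox derivative. Permuting the generators, we obtain $w\in M$ with $D_1(w)\neq0$. After multiplying $w$ by an element of $Q$, we may assume that the support of $D_1(w)$ meets $A$. Write
$$D_1(w)=\beta_0+\beta_1g_1+\cdots+\beta_lg_l,\qquad \beta_i\in\Z[A],\quad \beta_0\neq0,\quad g_i\in Q\setminus A.$$
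Take $1\neq b\in A$ and put $b_i=g_i^{-1}bg_i$. Since $A$ is torsion-free over $\Z[Q/A]$, we have $b_i\neq b$. Hence
$$\gamma=\beta_0(b-b_1)\cdots(b-b_l)$$
is a nonzero element of $\Z[A]$. Let $Y$ consist of $b,b_1,\ldots,b_l$ and the support of $\beta_0$. Apply the construction of Section \ref{secmod} to these $Y$ and $\gamma$.

\begin{proposition}\label{groth}
Let $T$ be a tile set without periodic tilings, and let $p>\max\{p_0,|T|\}$ be a prime. From $T$ and $p$ one can effectively find generators of a Grothendieck subgroup $G(T,p)$ of $S$ with the following properties. If $T$ has no tiling, then $G(T,p)=S$. If $T$ has a tiling, then $\pi(G(T,p))=\{p\}$.
\end{proposition}
\begin{proof}
Let $E=E(T,p)$ and put
$$\lambda=(b-\chi(b_1))\cdots(b-\chi(b_l))\in\Z[A].$$
For $i\geqslant1$ we have $bg_ie=g_ib_ie=\chi(b_i)g_ie$, so $\lambda g_ie=0$. The ring $\Z[A]$ is commutative, and therefore
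$$\lambda D_1(w)e=\lambda\beta_0e=\chi(\gamma)e.$$
Choose $\nu\in\Z$ with $\nu\chi(\gamma)\equiv-1\pmod p$, and put $m=\nu\lambda\cdot w$. Then $D_1(m)e=-e$.

Lemma \ref{sub} now gives a finitely generated subgroup $G=G(T,p)$ with $GM=S$ and $M/(G\cap M)\cong E$. It is a Grothendieck subgroup by Lemma \ref{prof} and Proposition \ref{mod}(b).

If $T$ has no tiling, then $E=0$ and $G=S$. If $T$ has a tiling, then $e\neq0$, while the nonzero element $s-\chi(s)$ of $\F_p[Q]$ annihilates $e$. So $\pi(G)=\{p\}$ by Lemma \ref{inv}.

Finally, the elements $w,s,t,a$, the finite set $Y$, and the values of $\chi_0$ on $s,t,Y$ do not depend on $T$ or $p$. With these fixed data one computes $\psi$, $\lambda$, $\nu$ and the relations in (\ref{defE}) from $T$ and $p$. The generators (\ref{gens}) are then explicit words in $x_1,\ldots,x_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
(a) Take the tile set $T_0$ from 4). For all sufficiently large primes $p$, the group $G(T_0,p)$ is a Grothendieck subgroup with $\pi(G(T_0,p))=\{p\}$. These groups are pairwise non-isomorphic. None is isomorphic to $S$, because $\pi(S)=\varnothing$.

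(b) Given a tile set $T$, form the tile set $T\times T_0$, imposing the rules in each coordinate. It has no periodic tiling, and it has a tiling if and only if $T$ has one. Choose a prime $p>\max\{p_0,|T\times T_0|\}$ and compute generators of $G=G(T\times T_0,p)$. If $T$ has no tiling, then $G=S$. If $T$ has a tiling, then $G\not\cong S$. Either algorithm would therefore contradict 5).
\end{proof}

\section{The theorem on finite images for groups with one defining relation}

\noindent In this section $n\geqslant7$. Let $\tilde F$ be the free group with basis $x_0,x_1,\ldots,x_n$. Define $\tilde S,\tilde M,\tilde Q,\tilde R,\tilde A$ from $\tilde F$ as $S,M,Q,R,A$ were defined from $F$. We regard $Q$ as a subgroup of $\tilde Q$, and let $\varepsilon\colon\tilde R\to R$ be the retraction given by $x_0\mapsto1$.

Choose $c\in\gp(x_6,x_7)^{(d-2)}$ with nontrivial image in $A$. For $j=0,\ldots,5$ put
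$$c_j=x_jcx_j^{-1},\qquad w_j=[c,c_j]\in\tilde M,\qquad \kappa_j=(c-1)(1-c_j)\in\Z[\tilde A].$$
The elements $c$ and $c_j$ commute in $\tilde Q$, so $D_i(w_j)=(1-c_j)D_i(c)+(c-1)D_i(c_j)$. This gives
\begin{equation}\label{dw}
D_j(w_j)=\kappa_j,\qquad D_i(w_j)=0\qquad(0\leqslant i,j\leqslant5,\ i\neq j).
\end{equation}
Note that $\kappa_j^*=c^{-1}c_j^{-1}\kappa_j$. Put $\kappa=\kappa_0\kappa_1\cdots\kappa_5$.

Apply the construction of Section \ref{secmod} to
$$Y=\{c,c_1,\ldots,c_5\}\subset A,\qquad \gamma=\varepsilon(\kappa)=-(c-1)^2\kappa_1\cdots\kappa_5\neq0,$$
the tile set $T_0$, and a prime $p>\max\{p_0,|T_0|\}$. It produces $s,t,\chi,\rho_1,\ldots,\rho_5$ and a nonzero module $E=Re$. Choose $\nu\in\Z$ with $\nu\chi(\gamma)^3\equiv1\pmod p$, and put
$$\omega=\kappa\,(s^{-1}\kappa s)(t^{-1}\kappa t)\in\Z[\tilde A].$$
Since $\kappa_0$ divides $\omega^*$, there is $\xi\in\Z[\tilde A]$ with $\xi\kappa_0=-\nu\omega^*$. Define
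$$r=ux_0\in\tilde S,\qquad\text{where}\quad u=\xi\cdot w_0+\sum_{j=1}^5\rho_j^*\cdot w_j\in\tilde M.$$
By (\ref{dw}),
\begin{equation}\label{dr}
D_0(r)=1-\nu\omega^*,\qquad D_j(r)=\rho_j^*\kappa_j\quad(j=1,\ldots,5).
\end{equation}

\begin{lemma}\label{onto}
For every finite $\tilde R$-module $V$ we have $\sum_{i=0}^nD_i(r)V=V$.
\end{lemma}
\begin{proof}
Make the character group $V^\vee=\Hom(V,{\bf Q}/\Z)$ a module by $(gf)(v)=f(g^{-1}v)$. Suppose that $f\in V^\vee$ vanishes on $\sum D_i(r)V$. We must show that $f=0$. We have $D_i(r)^*f=0$ for all $i$, so (\ref{dr}) gives
$$f=\nu\omega f,\qquad \kappa_j^*\rho_jf=0\quad(j=1,\ldots,5).$$
Let $V_0=\bigcap_l\kappa^lV^\vee$. This is a finite $\Z[\tilde A]$-module on which $\kappa$ acts bijectively. Hence so does each $\kappa_j^*$.

For $g\in\{1,s,t\}$ the element $g\omega g^{-1}$ is divisible by $\kappa$ in $\Z[\tilde A]$, and $gf=(\nu g\omega g^{-1})^lgf$ for all $l$. So $f$, $sf$ and $tf$ lie in $V_0$. It follows that every $\rho_jf$ lies in $V_0$, and therefore $\rho_jf=0$. Proposition \ref{mod}(a), applied to $V^\vee$ as an $R$-module, gives $f=0$.
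\end{proof}

Let $G$ be the quotient of $\tilde S$ by the normal closure of $r$.

\begin{proposition}\label{meas}
The element $r$ preserves measure on every finite solvable group of derived length at most $d$. The groups $G$ and $S$ have the same finite images.
\end{proposition}
\begin{proof}
Let $\Gamma$ be such a finite group, let $V=\Gamma^{(d-1)}$, and let $g\in\Gamma$. Modulo $V$ we have $r(g_0,\ldots,g_n)=g_0$. So there are exactly $|\Gamma/V|^n$ cosets of $V^{n+1}$ in $\Gamma^{n+1}$ on which $r$ takes values in $Vg$. Each of these cosets makes $V$ a $\tilde Q$-module. By (\ref{chain}) and Lemma \ref{onto}, each of them contains exactly $|V|^n$ solutions of $r=g$. The total is $|\Gamma|^n$.

In particular, $|\Hom(G,\Gamma)|=|\Gamma|^n=|\Hom(S,\Gamma)|$. Sort the homomorphisms by their images and use induction on $|\Gamma|$. We find that $G$ and $S$ have equally many epimorphisms onto $\Gamma$. All finite images of $G$ and $S$ are solvable of derived length at most $d$, so the second assertion follows.
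\end{proof}

\begin{proposition}\label{notfree}
The group $G$ is residually finite and is not isomorphic to $S$.
\end{proposition}
\begin{proof}
Since $r\equiv x_0$ modulo $\tilde M$, we have $G/G^{(d-1)}=Q$. Put
$$\delta_i=\varepsilon(D_i(r)),\qquad \delta=(\delta_0,\ldots,\delta_n),\qquad P=R^{n+1}/R\delta.$$
Let $\mathcal R$ be the normal closure in $\tilde F$ of a word representing $r$. The kernel of $\tilde F\to Q$ is $N=\mathcal R\tilde F^{(d-1)}$, and $\mathcal R\tilde F^{(d)}=\mathcal R[N,N]$. The Magnus embedding of $\tilde F/[N,N]$ takes $\mathcal R[N,N]/[N,N]$ onto $R\delta$. Hence $G$ embeds in $P\rtimes Q$.

We show that $P$ is torsion-free. By (\ref{dr}), the elements $\delta_0=1-\nu\varepsilon(\omega)^*$ and $\delta_1=p\kappa_1$ lie in the factorial ring $\Z[A]$. They are coprime, because $\kappa_1$ divides $\delta_0-1$ and $\delta_0$ has augmentation $1$. Suppose that $\beta v=\alpha\delta$, where $v=(v_0,\ldots,v_n)\in R^{n+1}$, $\alpha\in R$ and $0\neq\beta\in R$. In the skew field of fractions of $R$ put $\eta=\beta^{-1}\alpha$. Then $v=\eta\delta$, so $v_0\delta_1=v_1\delta_0$. Since $R$ is a free right $\Z[A]$-module, coprimality gives $v_0\in R\delta_0$. Thus $\eta\in R$ and $v\in R\delta$, as required. By Lemma \ref{ore} and 3), $G$ is residually finite.

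Next we show that $P$ is not projective. For $i\geqslant1$ the derivative $D_i$ commutes with the substitution $x_0\mapsto1$, and this substitution takes $w_0$ to $1$. Hence
$$\delta_i^*=\sum_{j=1}^5D_i(w_j)^*\rho_j\qquad(i\geqslant1),$$
and these elements annihilate the generator $e$ of $E$. Also $\delta_0^*e=(1-\nu\chi(\gamma)^3)e=0$. If $P$ were projective, then $R\delta\cong R$ would be a direct summand of $R^{n+1}$. We would then have $\sum\delta_i\alpha_i=1$ for some $\alpha_i\in R$, and so $e=\sum\alpha_i^*\delta_i^*e=0$. This contradicts $E\neq0$.

For a group $X$ with augmentation ideal $\Delta_X$, consider the module
$$\Z[X/X^{(d-1)}]\otimes_{\Z[X]}\Delta_X.$$
Whether it is projective over $\Z[X/X^{(d-1)}]$ depends only on the isomorphism class of $X$. It is presented by the Fox Jacobian matrix of any presentation of $X$, and relators from the $d$-th derived subgroup of the free group contribute zero rows. So this module is $R^n$ for $X=S$ and is $P$ for $X=G$. Hence $G\not\cong S$.
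\end{proof}

\noindent If $r$ were primitive, $G$ would be isomorphic to $S$. So Propositions \ref{meas} and \ref{notfree} prove Theorem \ref{th2}.

\section{The embedding theorem for groups in the genus of a free solvable group}

\noindent For a group $L$ put $\Omega(L)=\varprojlim(\Z/q\Z)[L/U]$, where $q$ runs over the positive integers and $U$ over the normal subgroups of finite index in $L$. The upper bound in the next proof is a special case of the approximation theorem for amenable groups \cite{LLS}; we prove it directly. Approximation of ranks modulo $p$ was applied to the genus of a free group in \cite{JZ}.

\begin{lemma}\label{tf}
If $L\leqslant W_{k,j}$, then $\Omega(L)$ is a torsion-free $\Z[L]$-module.
\end{lemma}
\begin{proof}
Suppose that $\xi\mu=0$, where $0\neq\xi\in\Z[L]$ and $0\neq\mu\in\Omega(L)$. The ring $\Omega(L)$ is the product over all primes $p$ of the rings $\varprojlim_U\Z_p[L/U]$, where $\Z_p$ denotes the $p$-adic integers. So we may assume that $\mu$ lies in one of these factors. Divide $\xi$ and $\mu$ by the largest possible powers of $p$ and reduce modulo $p$. We obtain $\xi\mu=0$ with $0\neq\xi\in\F_p[L]$ and $0\neq\mu\in\varprojlim_U\F_p[L/U]$. Fix $U$ such that $\mu$ has nonzero image in $\F_p[L/U]$, and put $h=|L:U|$.

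The solvable group $L$ is amenable. So there is a finite nonempty set $\Phi\subseteq L$ such that the set $\Psi=(\operatorname{supp}\xi)^{-1}\Phi$ satisfies
$$|\Psi|-|\Phi|<|\Psi|/h.$$
By 3), there is a normal subgroup $U_1$ of $p$-power index in $L$ such that $\Psi$ maps injectively to $L/U_1$. Put $\Gamma=L/(U\cap U_1)$ and $\Pi=U/(U\cap U_1)$. Then $\Pi$ is a $p$-group of index $h$ in $\Gamma$. We identify $\Psi$ with its image in $\Gamma$, and estimate the dimension of the right ideal
$$X=\{v\in\F_p[\Gamma]\mid\xi v=0\}$$
in two ways.

The image $\bar\mu$ of $\mu$ lies in $X$. Expand $\bar\mu$ in the free right $\F_p[\Pi]$-module $\F_p[\Gamma]$, using coset representatives as a basis. By the choice of $U$, some coefficient has nonzero augmentation, and so it is a unit of the local ring $\F_p[\Pi]$. Hence $\bar\mu\F_p[\Pi]\cong\F_p[\Pi]$, and
\begin{equation}\label{low}
\dim X\geqslant|\Gamma|/h.
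\end{equation}

Now regard the elements of $X$ as functions on $\Gamma$. For $g\in\Phi$, the coefficient of $g$ in $\xi v$ is a linear form in the values of $v$ on $\Psi$, and its vector of coefficients is $\xi^*g$. These $|\Phi|$ forms are linearly independent, because $\F_p[L]$ has no zero divisors. So the restriction of $X$ to $\Psi$ has dimension at most $|\Psi|-|\Phi|$. Since $X$ is a right ideal, the same holds for each translate $\Psi g$, $g\in\Gamma$.

Choose $\Theta\subseteq\Gamma$ such that restriction is an isomorphism $X\to\F_p^\Theta$. Then $|\Theta\cap\Psi g|<|\Psi|/h$ for all $g\in\Gamma$. Summing over $g$, we get $|\Theta|\,|\Psi|<|\Gamma|\,|\Psi|/h$. Thus $\dim X=|\Theta|<|\Gamma|/h$, which contradicts (\ref{low}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We use induction on $d$, the case $d=0$ being trivial. Let $d\geqslant1$, and put $N=F^{(d-1)}$, $Q=F/N$ and $S=F/[N,N]$. Let $G$ be a finitely generated residually finite group with the same finite images as $S$. By \cite{DFPR} we may identify $\widehat G$ with $\widehat S$. Then $G$ is a dense subgroup of $\widehat S$.

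Let $L$ be the image of $G$ in $\widehat Q$. It is finitely generated and residually finite. Its finite images are $n$-generated and solvable of derived length at most $d-1$, so they are images of $Q$. Conversely, every finite image of $Q$ is an image of $L$, because $L$ is dense in $\widehat Q$. By the inductive hypothesis, $L$ embeds in some $W_{k,d-1}$. Further, the natural map $\widehat L\to\widehat Q$ is a surjection between isomorphic finitely generated profinite groups. Such groups are Hopfian, so this map is an isomorphism. It identifies $\Omega(L)$ with $\Omega(Q)$.

Let $N_0$ be a normal subgroup of finite index in $F$ containing $[N,N]$, and put $N_1=N_0N$. The group $N_1/N_0$ is finite abelian, so $N_0\geqslant[N_1,N_1]N_1^q$ for some $q\geqslant 1$. Thus $\widehat S$ is the inverse limit of the finite groups $F/[N_1,N_1]N_1^q$, where $N_1\geqslant N$ is normal of finite index in $F$. By 1), these groups embed compatibly in $(\Z/q\Z)[F/N_1]^n\rtimes F/N_1$. Passing to the limit, we obtain the profinite Magnus embedding (cf.\ \cite{Re})
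$$\widehat S\leqslant\Omega(Q)^n\rtimes\widehat Q.$$

Consequently $G\leqslant\Omega(L)^n\rtimes L$. Let $P$ be the $\Z[L]$-submodule of $\Omega(L)^n$ generated by the first components of a finite generating set of $G$. Then $G\leqslant P\rtimes L$, and $P$ is torsion-free by Lemma \ref{tf}. By Lemma \ref{ore}, $G$ embeds in $W_{k',d}$ for some $k'$.
\end{proof}

\end{document}
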